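\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\sm}{\setminus}

\title{A dichotomy for independent sets in\\ finitely defined classes of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alekseev showed in 1982 that the maximum independent set problem is NP-hard in every class defined by finitely many forbidden induced subgraphs, unless one of them is a disjoint union of paths and subdivided claws. The remaining classes have long been conjectured to admit polynomial-time algorithms, but the best general bound has been quasi-polynomial. We prove the conjecture, for the weighted problem and with no restriction on the number of components of the forbidden graph. The main tool is a Ramsey-type theorem: in these classes, an independent set can be separated from any sufficiently dense set of other vertices by a first-order formula of bounded length.
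\end{abstract}

\section{Introduction}

A set of vertices is {\it independent} if no two of its members are adjacent. The {\sc maximum weight independent set} (MWIS) problem asks for a heaviest independent set in a graph with positive integer weights on its vertices. With unit weights it is the {\sc maximum independent set} (MIS) problem.

Let $\mathcal S$ be the class of forests in which every component has at most three leaves. Alekseev~\cite{Ale82} proved that if a finite set $M$ contains no graph from $\mathcal S$, then MIS is NP-hard for $M$-free graphs. It has been conjectured that this is the only source of hardness, that is, that forbidding any one graph from $\mathcal S$ makes the problem polynomial (see \cite{Ale03,Loz17,GLMPPR}).

The first positive results came from augmentation. Minty~\cite{Minty} and Sbihi~\cite{Sbihi} solved MIS for claw-free graphs, and Alekseev~\cite{Ale04} solved it for fork-free graphs (see \cite{LM} for weights). Dabrowski, de Werra, Lozin and Zamaraev~\cite{DWLZ} combined augmentation with a Ramsey-type theorem to handle $(S_{1,1,3},K_{p,p})$-free graphs, and asked about the weighted case. Other methods settled the paths $P_5$ and $P_6$ \cite{LVV,GKPP} and disjoint unions of claws~\cite{BM}.

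For a general $F\in\mathcal S$, the best results are of two kinds. Gartland et al.~\cite{GLMPPR}, extending \cite{GL}, solved MWIS for $F$-free graphs in quasi-polynomial time. Polynomial time was obtained when a biclique is also excluded, first as a subgraph~\cite{ACDPR} and recently, by Chudnovsky and Rz\k{a}\.zewski~\cite{CR}, as an induced subgraph. The last result answers the question from \cite{DWLZ}.

Here we prove the whole conjecture: {\it for every $F\in\mathcal S$, MWIS can be solved in polynomial time for $F$-free graphs} (Theorem~\ref{thm:main}). This determines the complexity of MIS and MWIS in every class defined by finitely many forbidden induced subgraphs.

The closest earlier work is \cite{CR}, together with the results of Hajebi and Spirkl~\cite{HS} on which it builds. There, the absence of bicliques yields hitting sets and separators of bounded independence number. Such sets need not exist in our setting. We replace them by sets that avoid the optimal solution and have short definitions. Definitions grow longer when separators are combined, so we also need a new way of keeping them short throughout a recursion.

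The rest of this section fixes notation. Section~\ref{sec:cont} introduces containers, and Section~\ref{sec:ramsey} proves our Ramsey-type theorem about them. Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:con} lists open problems.

\medskip
We identify a vertex set with the subgraph it induces. The set of vertices outside $X$ with a neighbour in $X$ is $N(X)$, and $N[X]=X\cup N(X)$. Two sets are {\it anticomplete} if they are disjoint and no edge joins them; otherwise they {\it touch}. A graph is {\it $M$-free} if it has no induced subgraph isomorphic to a member of $M$. The tree $S_{a,b,c}$ consists of three paths of lengths $a,b,c$ with a common end.

Every graph in $\mathcal S$ is an induced subgraph of some $kS_{t,t,t}$, the disjoint union of $k$ copies of $S_{t,t,t}$. We therefore fix $k\ge1$ and $t\ge2$, and put $F=kS_{t,t,t}$ and $f=|V(F)|$. A {\it $j$-spider} is an induced subgraph consisting of a {\it centre} and $j$ pairwise anticomplete $t$-vertex paths, its {\it legs}, each adjacent to the centre at its first vertex only. A {\it long claw} is a $3$-spider. A subdivision of $K_f$ is {\it proper} if every edge is subdivided. Every proper subdivision of $K_f$ contains an induced $F$.

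\section{Containers}\label{sec:cont}

Give each graph an arbitrary linear order on its vertices. The {\it complexity} of a vertex set is the least length of a first-order formula that defines it, using adjacency, the order, and vertices as parameters. Let $\mathcal Z_c$ consist of all unions of sets whose complexities sum to at most $c$. For fixed $c$, this family can be listed in polynomial time. For an independent set $I$, put
\[
\kappa_I(X)=\min\{c:\ \text{some } Z\in\mathcal Z_c \text{ contains } X\sm I \text{ and is disjoint from } I\}.
\]
If $\kappa_I(X)$ is bounded, an algorithm that does not know $I$ can still discard $X\sm I$ and keep $I$, by trying polynomially many sets. Approximating an unknown set in this way is the idea of the container method of \cite{ACPRS}.

To show that $\kappa_I$ is bounded on sets of some kind, we take a sequence of examples on which it tends to infinity and derive a contradiction in their non-principal ultraproduct (see \cite{CK}). We recall the facts needed. A set, family or function is {\it internal} if it is an ultraproduct of such objects in the finite graphs. By \L o\'s's theorem, statements about finite graphs remain true for internal objects. In particular, we can make extremal choices from internal families of vertex sets. Integers of the ultraproduct are either finite or infinite. An internal property of all finite integers holds for some infinite one ({\it overspill}), and countably many infinite integers have an infinite lower bound ({\it saturation}).

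{\it Until Theorem~\ref{thm:cont}, $(G,I)$ is an ultraproduct of $F$-free graphs with independent sets, $\kappa=\kappa_I$, and all vertex sets are internal.} A {\it region} is a set of finite complexity, and a {\it container} is a region containing $I$. Regions are closed under Boolean operations, neighbourhoods and taking initial segments.

A {\it cost} is an internal, integer-valued, monotone and subadditive function $\rho$ on vertex sets that is zero on $\emptyset$ and finite on singletons. It is {\it proper} if $\rho\le\kappa$. A set is {\it small} if its cost is finite, and {\it large} otherwise. A vertex $v$ is {\it full} on $B$ if $B\sm N(v)$ is small, and {\it null} on $B$ if $B\cap N(v)$ is small. A pair $(A,B)$ of large sets, not necessarily disjoint, is {\it full} ({\it null}) if every vertex of $A$ is full (null) on $B$. A {\it list} is a finite collection of large sets. Given a list, a set is {\it clean} if none of its vertices is full on a listed set.

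A set disjoint from $I$ is {\it scattered} if it is independent and no two of its vertices have a common neighbour in $I$. It is {\it tight} if its scattered subsets have finitely bounded size. It is {\it linked} if every two of its vertices, equal or not, have a common neighbour in $I$. A finite union of linked sets is tight.

We use five simple facts.
\begin{enumerate}[(F1)]
\item {\it If $X$ and $Y$ are disjoint independent sets and $X$ is finite, then the vertices of $Y$ have at most $(|X|+1)^f$ different neighbourhoods in $X$.} Otherwise the Sauer--Shelah lemma gives $f$ shattered vertices, and hence an induced proper subdivision of $K_f$.

\item {\it If $A$ and $B$ are large, possibly for different costs, then $A$ has a large subset in which either every vertex or no vertex is full on $B$. The same holds for ``null''.} Let $A_c$ consist of those $v\in A$ for which $B\sm N(v)$ has cost at most $c$. If $A_c$ is small for every finite $c$, then for some infinite $c$ it has at most half the cost of $A$, and we take $A\sm A_c$.

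\item {\it If $Z$ is disjoint from $K$, no vertex of $Z$ is full on $K$, and $K\cap N(Z)$ is large, then $Z$ has an initial segment $Z'$ with both $K\cap N(Z')$ and $K\sm N(Z')$ large.} Choose an infinite $e\le\rho(K\cap N(Z))$ with $2e\le\rho(K\sm N(z))$ for all $z\in Z$, and take the shortest $Z'$ with $\rho(K\cap N(Z'))\ge e$.

\item {\it For a proper cost, every large region meets $I$, and $N[x]$ is small for every $x\in I$. A set disjoint from $I$ is $\kappa$-small if and only if some container avoids it.} This is immediate from the definitions.

\item {\it For a proper cost $\rho$ and a large set $B$, the set $H(B)=\{v:\rho(B\sm N(v))\le\rho(B)/3\}$ is linked and contains every vertex that is full on $B$.} Apply (F4) to the regions $N(u)\cap N(v)$ with $u,v\in H(B)$.
\end{enumerate}

\section{Polynomial families of containers}\label{sec:ramsey}

Our goal is to show that every tight set is $\kappa$-small. After some preparation (Section~\ref{sec:aux}), we show that a large linked set forces one long claw (Section~\ref{sec:one}), and then that it forces $k$ anticomplete ones (Section~\ref{sec:many}).

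\subsection{Full pairs and null pairs}\label{sec:aux}

The first lemma is the greedy embedding of Erd\H{o}s and Hajnal~\cite{EH}.

\begin{lemma}\label{lem:null}
Let $A$ and $B$ be large, each for its own cost. Suppose that there is no full pair each of whose members is a large subset of $A$ or of $B$. Then there is a null pair $(A',B')$ with $A'\subseteq A$ and $B'\subseteq B$.
\end{lemma}
\begin{proof}
Suppose not. Order the vertices of the bipartite graph $F$ with one side first. Give the vertices of the first side the candidate set $A$, and the others the candidate set $B$. We embed the vertices in turn. By (F2), the current candidate set has a vertex $v$ that is full on no later candidate set and, if we are on the first side, is null on no candidate set of the second side. Choose $v$, and restrict each later candidate set to the neighbours or the non-neighbours of $v$, as $F$ requires. All these sets stay large, so we obtain an induced $F$.
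\end{proof}

A {\it mass} on a graph is a monotone subadditive real function $\mu$ on its vertex subsets, equal to $0$ on $\emptyset$ and to $1$ on the whole vertex set. The next theorem is proved in \cite{LPSS} for every tree whose vertices of degree at least three lie on one path. It applies to $F$, which is an induced subgraph of such a tree.

\begin{theorem}[\cite{LPSS}]\label{thm:LPSS}
There is $\delta>0$ such that every $F$-free graph with a mass $\mu$ has a vertex $v$ with $\mu(\{v\})\ge\delta$ or $\mu(N(v))\ge\delta$, or two anticomplete sets of mass at least $\delta$.
\end{theorem}

Part (a) of the next lemma uses sampling arguments in the style of \cite{DSW,HW}.

\begin{lemma}\label{lem:tight}
Let $X$ be tight and let $\rho$ be a proper cost.
\begin{enumerate}[(a)]
\item There is a finite bound on the number of pairwise anticomplete large subsets of $X$.
\item If $X$ is large, then it contains a full pair.
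\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose $X$ has no scattered subset of size $r$. Let $m$ be the Ramsey number $R(r,f)$ and let $\varepsilon=1/(2m^3)$. Choose a sufficiently large finite $q$, and then a sufficiently large finite $M$. Let $X_1,\dots,X_M\subseteq X$ be large and pairwise anticomplete. Consider the game in which one player picks $x\in I$ and the other picks one vertex from each $X_i$. The first player receives the proportion of these $M$ vertices that are adjacent to $x$. We apply the minimax theorem.

Suppose the value is at most $\varepsilon$. Sample $m$ vertices independently, each as a uniformly random coordinate of an optimal random play of the second player. Any fixed $x\in I$ is adjacent to a sample with probability at most $\varepsilon$. So with positive probability the samples lie in different sets $X_i$, and for no two of them is their first common neighbour in $I$ adjacent to a third. By Ramsey's theorem, either $r$ samples are scattered, or $f$ samples and their pairwise common neighbours induce a proper subdivision of $K_f$. Both are impossible.

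So there are a distribution $\nu$ on $I$ and at least $\varepsilon M/2$ indices $i$ such that $\nu(N(y))\ge\varepsilon/2$ for all $y\in X_i$. Assign a different such set $X_T$ to each $T\subseteq\{1,\dots,q\}$. Sample $x_1,\dots,x_q$ independently from $\nu$. Let $y_T$ be the first vertex of $X_T$ with no neighbour in $\{x_i:i\in T\}$, which exists by (F4), and put $U_T=\{i:x_i\in N(y_T)\}$. Each $i\notin T$ lies in $U_T$ with probability at least $\varepsilon/2$. So for some outcome the average of $|U_T|$ is at least $\varepsilon q/4$, and then $|U_T|\ge\varepsilon q/8$ for at least $\varepsilon2^q/8$ sets $T$. Since $T\cap U_T=\emptyset$, each such value of $U_T$ arises from at most $2^{q-\varepsilon q/8}$ sets $T$. Thus the independent vertices $y_T$ have at least $\varepsilon2^{\varepsilon q/8}/8$ different neighbourhoods in $\{x_1,\dots,x_q\}$, contrary to (F1).

(b) Suppose not, and let $X'\subseteq X$ be large. Applying Lemma~\ref{lem:null} once in each direction gives two large subsets of $X'$ that form a null pair in both orders. Repeating inside one of them, we obtain large sets $X_1,\dots,X_m\subseteq X'$, for a finite $m>1/\delta$, with $(X_i,X_j)$ null whenever $i\ne j$. On their union take the mass
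\[
\mu(Y)=\frac1m\sum_{i=1}^m\frac{\rho(Y\cap X_i)}{\rho(X_i)}.
\]
Every vertex and every neighbourhood has mass less than $\delta$. By Theorem~\ref{thm:LPSS}, $X'$ contains two anticomplete large sets. Iterating this contradicts (a).
\end{proof}

A few vertices may together dominate a large set although none of them is full on it. The next lemma lets us avoid this. For a finite set $Z$, the {\it $Z$-cells} of $B$ are the classes of vertices of $B\sm Z$ with the same neighbourhood in $Z$.

\begin{lemma}\label{lem:avoid}
Let $B_1,B_2$ be large for a proper cost, let $h$ be finite, and let $\mathcal Q$ be a family, not necessarily internal, of sets of size at most $h$. Suppose that for every finite $Z$ with both sets $B_i\sm N[Z]$ large, some member of $\mathcal Q$ is anticomplete to $Z$ and has no vertex that is full on a large $Z$-cell of $B_1$ or $B_2$. Then both sets $B_i\sm N[Q]$ are large for some $Q\in\mathcal Q$.
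\end{lemma}
\begin{proof}
Suppose not. Start with $Z=\emptyset$ and repeat the following step. Take the member $Q$ given by the hypothesis, and choose $i$ with $B_i\sm N[Q]$ small. Some $z\in Q$ is not null on at least a $1/h$ fraction of the large cells of $B_i$. Add $z$ to $Z$. As $z$ is full on no large cell, both sets $B_j\sm N[Z]$ stay large, and the number of large cells of $B_i$ grows by a factor of at least $1+1/h$.

The set $Z$ stays independent and disjoint from $I$, and the number of large cells is exponential in $|Z|$. By (F4), the neighbourhood in $Z$ that defines a large cell is also that of a vertex of $I$. This contradicts (F1).
\end{proof}

\subsection{Finding one long claw}\label{sec:one}

Fix a proper cost. Let $K$ be a large subset of a region $D$. A {\it supply} for $(K,D)$ consists of regions $L,R\subseteq D$ and a full pair $(K_2,K_1)$ of subsets of $K$ such that
\begin{itemize}
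\item $K_1\subseteq R$, and $K_2$ is anticomplete to $L$;
\item every vertex of $R$ starts an induced path with $t$ further vertices, all in $L$.
\end{itemize}
The supply is {\it clean} if $L$ is clean. We call $(K,D)$ {\it rich} if, for every large $K'\subseteq K$, every region $D'$ with $K'\subseteq D'\subseteq D$ and every list, there is a clean supply for $(K',D')$.

\begin{lemma}\label{lem:rich}
If $(K,D)$ is rich, then $D$ contains a long claw.
\end{lemma}
\begin{proof}
We show by induction on $j$ that, for all $K'$, $D'$ and lists as above, there is a large $K''\subseteq K'$ each of whose vertices is the centre of a $j$-spider in $D'$ with clean legs. The case $j=0$ is trivial.

For the step, take a clean supply $L,R,K_2,K_1$ for $(K',D')$. We claim that the induction hypothesis can be applied inside $K_2$ and $D'\sm N[L]$ in such a way that $K_1\sm N[Q]$ is large for the union $Q$ of the legs of each resulting spider. Otherwise every such application, with any longer list, yields some $Q$ with $K_1\sm N[Q]$ small. These sets $Q$ satisfy the hypothesis of Lemma~\ref{lem:avoid} for $K_1,K_2$: given $Z$, use $K_2\sm N[Z]$ and $D'\sm N[L\cup Z]$, and add the large cells to the list. The conclusion of that lemma is then a contradiction.

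Now let $y\in K''$ have legs $Q$. As $y$ is full on $K_1$, the region $(R\cap N(y))\sm N[Q]$ is large, so it contains some $x\in I$. The vertex $x$ and the first $t-1$ vertices of its path in $L$ form one more clean leg.
\end{proof}

We build supplies in two ways, depending on how far a linked set is from a clique. To measure this, define $\tau$ in each finite graph by recursion on $|X|$. Put $\tau(\emptyset)=0$. For a non-empty $X$ disjoint from $I$, let $\tau(X)$ be the least of the numbers
\[
\kappa(X),\qquad \tau(X')+\tau(X''),\qquad 1+\max_{y\in X}\tau(X\sm N[y]),
\]
where $X',X''$ range over the partitions of $X$ into two non-empty parts. In general put $\tau(X)=\tau(X\sm I)$. Induction shows that $\tau$ is monotone, so it is a proper cost.

\begin{lemma}\label{lem:tau}
Let $X$ be disjoint from $I$.
\begin{enumerate}[(a)]
\item If $X$ is $\tau$-large, then so is $X\sm N[y]$ for some $y\in X$.
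\item If $X$ is $\tau$-small and $\kappa$-large, then $(K,K)$ is a $\kappa$-full pair for some $K\subseteq X$.
\item Let $X$ be $\tau$-small and $H,H'\subseteq X$. If $H'\sm N[Y]$ is $\kappa$-large for every finite $Y\subseteq H$, then $\tau(H)<\tau(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the third expression. For (b), take a $\kappa$-large $K\subseteq X$ with $\tau(K)$ least. Only the third expression can attain $\tau(K)$, so every $K\sm N[y]$ with $y\in K$ is $\kappa$-small.

We prove (c) by induction on $\tau(X)$. The first expression is infinite. If the second attains $\tau(X)$, then one of the parts of $H'$, say $H'\cap X'$, still satisfies the hypothesis. So $\tau(H\cap X')<\tau(X')$, while $\tau(H\cap X'')\le\tau(X'')$. If the third attains $\tau(X)$, then $\tau(H\sm N[y])<\tau(X\sm N[y])\le\tau(X)-1$ for every $y\in H$. In both cases $\tau(H)<\tau(X)$.
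\end{proof}

\begin{lemma}\label{lem:thick}
If a region $D$ contains a $\tau$-large linked set $A$, then it contains a long claw.
\end{lemma}
\begin{proof}
Suppose it does not. We use the cost $\tau$ and show that $(A,D)$ is rich, contrary to Lemma~\ref{lem:rich}. The hypotheses pass to large subsets of $A$ and to subregions containing them. So it suffices to fix a list and find a clean supply for $(A,D)$.

A {\it frame} $(P,R,K)$ consists of a finite induced path $P$ in $D$ with last vertex $y$, a region $R\subseteq D\cap N(y)$ anticomplete to $P-y$, and a large set $K\subseteq A\cap N(R\cap I)$ anticomplete to $P$.

A frame can be {\it extended} using any full pair $(K_2,K_1)$ in $K$ and any region $E$ with $K_1\subseteq E\subseteq D$. Such a pair exists by Lemma~\ref{lem:tight}(b). Choose $y'\in K_2$ with $K_2\sm N[y']$ large, choose a neighbour $x\in R\cap I$ of $y'$, and put
\[
P'=Pxy',\qquad R'=(E\cap N(y'))\sm N[P\cup\{x\}],\qquad K'=K_2\sm N[\{x,y'\}].
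\]
The pair $(K',K_1\cap R')$ is full, so $(P',R',K')$ is a frame by (F4). The same construction without $P$ and $x$ gives a first frame.

Consider a frame with $|P|>t$. By (F3), there is $X\subseteq R\cap I$ such that $K_1=K\cap N(X)$ and $K_2=K\sm N(X)$ are large. Extend $(P,R,K_2)$ $t$ times. Let $Y$ be the set of added vertices and let $K_3$ be the final large set. Put $Z=R\sm N[Y]$. Every vertex of $Y$ is in $K_2$, or is in $I$ and has a neighbour in $K_2$. Hence $X\subseteq Z$.

\smallskip
{\it (1) $Z$ is anticomplete to $K_3$.} Any $v\in K_3$ ends an induced path $PYxv$ in $D$. A neighbour of $v$ in $Z$ would close an induced cycle through $y$ of length at least $2t+3$. With $P$, this gives a long claw centred at $y$.

\smallskip
{\it (2) There is a full pair $(K_3',K_1')$ with $K_3'\subseteq K_3$ and $K_1'\subseteq K_1$.} First, no such pair is null. If one is, extend $(P,R,K_3')$ $t$ times, adding a set $Y'$. Since $X$ avoids $N[Y']$, the triple $(P,R\sm N[Y'],K_1'\sm N[Y'])$ is a frame. Extending it $t$ times with $E=D\sm N[Y']$ gives a third leg at $y$.

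Now suppose no such pair is full either. By (F2) and Lemma~\ref{lem:tau}(a), we can choose pairwise non-adjacent $z_1,z_2,\ldots\in K_3$ so that their common non-neighbourhood in $K_3$ stays large, and each is neither full nor null on any cell of $K_1$ defined by its predecessors. After $m$ steps there are $2^m$ large cells, contrary to (F4) and (F1). This proves (2).

\smallskip
Let $H^*$ be the union of the sets $H(B)$ over the listed sets $B$. If $H^*\cap Z$ is $\kappa$-small, intersect $Z$ with a container that avoids it. This makes $Z$ clean and keeps $X\subseteq Z$, so in either case $K_1\subseteq N(Z)$. Now extend the original frame using the pair from (2), and repeat the whole procedure. At step $i$, write $Z_i$ for the region $Z$ and use
\[
E=(D\cap N(Z_i))\sm N[Z_1\cup\dots\cup Z_{i-1}].
\]
This region contains the current $K_1$, by (1) at the earlier steps.

The regions $Z_1,Z_3,Z_5,\dots$ are pairwise anticomplete, and so are $Z_2,Z_4,\dots$. As $H^*$ is tight, Lemma~\ref{lem:tight}(a) shows that all but finitely many $Z_i$ are clean. For a sufficiently late step $i$, take $L=Z_{i-t+1}\cup\dots\cup Z_i$, together with the region $R'$ and the full pair produced by that extension. This is a clean supply.
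\end{proof}

The second construction adapts the covering procedure of \cite{LPSS}. Fix a proper cost, a list and a set $K$. A region is {\it wide} if its intersection with $K$ is large. Cutting the vertex order at a suitable point splits any wide region into two. A pair $(D_1,D_2)$ of disjoint wide regions is {\it open} if some clean region $Z\subseteq D_1$ has no vertex full on $K\cap D_2$ and has $D_2\cap N(Z)$ wide.

\begin{lemma}\label{lem:open}
Let $D_1,D_2$ be disjoint wide regions, and suppose that every pair of disjoint wide regions in $D_1\cup D_2$ is open. Then there are a clean region $L\subseteq D_1\cup D_2$ and disjoint wide regions $R,E\subseteq D_2$ such that $E$ is anticomplete to $L$, and every $v\in R$ starts an induced path $vz_t\dots z_1$ with $z_1\in L\cap D_1$ and $z_2,\dots,z_t\in L\cap D_2$.
\end{lemma}
\begin{proof}
By (F3), there is a clean region $Z_1\subseteq D_1$ such that $D_2\cap N(Z_1)$ and $D_2\sm N(Z_1)$ are wide. Repeat with this new pair, for $t$ steps in all. Let $(R,E)$ be the last pair and $L=Z_1\cup\dots\cup Z_t$.
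\end{proof}

The extremal choices in the next two proofs were suggested by Farber's argument for $2K_2$-free graphs~\cite{Far}, which also underlies \cite{BM}.

\begin{lemma}\label{lem:one}
If a region $D$ contains a $\kappa$-large linked set, then it contains a long claw.
\end{lemma}
\begin{proof}
Suppose it does not. We use the cost $\kappa$. By Lemma~\ref{lem:thick}, the maximum of $\tau$ over the linked subsets of $D$ is finite. By Lemma~\ref{lem:tau}(b), there is a full pair $(K,K)$ with $K\subseteq D\sm I$. As before, it suffices to fix a list and find a clean supply for $(K,D)$. Lemma~\ref{lem:open} provides one, unless every wide subregion of $D$ contains a pair of disjoint wide regions that is not open. Assume this is so.

Let $H^*$ be the union of the sets $D\cap H(B)$ over the listed sets $B$, so that $\tau(H^*)$ is finite. We obtain a contradiction by proving the following for every finite $j$.

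\smallskip
{\it Every wide region $D'\subseteq D$ contains a set $H$ such that $\tau(H)\ge j$, the set $H\sm H^*$ is linked, and no vertex of $H\sm H^*$ is null on $K\cap D'$.}

\smallskip
For $j=0$ take $H=\emptyset$. Assume the statement for $j$, take a pair $(D_1,D_2)$ in $D'$ that is not open, and put $K_2=K\cap D_2$. Given $e\le\kappa(K_2)$, call $H\subseteq D_2$ {\it admissible} if $\tau(H)\ge j$, the set $H\sm H^*$ is linked, and $\kappa(K_2\cap N(v))\ge e$ for all $v\in H\sm H^*$.

We can fix an infinite $e$ such that every region $E\subseteq D_2$ with $K_2\sm E$ small contains an admissible set. Indeed, for each finite $c$, the regions $E$ of complexity at most $c$ with $\kappa(K_2\sm E)\le c$ form an internal family. So one infinite $e_c$ serves them all, and saturation gives $e$.

Choose a maximal $X\subseteq I\cap D_1$ that is anticomplete to some admissible set $H$. We claim that $D_2\cap N(Z)$ is wide for every region $Z$ with $X\subseteq Z\subseteq D_1$. If $X=I\cap D_1$, then $D_1\sm Z$ is small. So $Z$ contains a vertex of $K$, and this vertex is full on $K_2$. Otherwise take $x\in(I\cap D_1)\sm X$. If the claim failed, $D_2\sm N(Z\cup\{x\})$ would contain an admissible set, contrary to the maximality of $X$.

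Let $H'$ consist of those $v\in D_1$ with $v\in H^*$ or $\kappa(K_2\sm N(v))\le e/3$. For every finite $Y\subseteq H$ and every container $U$, the claim applies to $Z=(D_1\cap U)\sm N[Y]$. Since $(D_1,D_2)$ is not open, $Z$ meets $H'$. By (F4), $H'\sm N[Y]$ is therefore large, and Lemma~\ref{lem:tau}(c) gives $\tau(H\cup H')\ge j+1$.

Finally, a vertex of $H'\sm H^*$ and a vertex of $(H\cup H')\sm H^*$ have a common neighbourhood in $K_2$ of cost at least $e/3$. So they have a common neighbour in $I$. Thus $H\cup H'$ proves the statement for $j+1$.
\end{proof}

\subsection{Finding many long claws}\label{sec:many}

\begin{lemma}\label{lem:many}
Every tight set is $\kappa$-small.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:tight}(b) and (F5), it suffices to consider linked sets. Let $\lambda(X)$ be the maximum of $\kappa$ over the linked subsets of $X$. This is a proper cost, and we use it throughout the proof. We show that every large region $D$ contains a long claw $Q$ with $D\sm N[Q]$ large. If $V(G)$ were large, $k$ applications would then give an induced $F$.

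Suppose $D$ is a counterexample. By Lemma~\ref{lem:one}, every large region contains a long claw. We take $K=V(G)$, so that wide means large.

\smallskip
{\it (1) For every list, every pair $(D_1,D_2)$ of disjoint large regions in $D$ is open.} Choose a maximal $X\subseteq I\cap D_1$ that is anticomplete to some long claw $Q\subseteq D_2$. The region $D_1\sm N[Q]$ is small, so its linked subsets are $\kappa$-small. By (F4) and (F5), intersecting it with a container gives a clean region $Z\supseteq X$ with no vertex full on $D_2$. The region $D_1\sm Z$ is large, so it contains some $x\in I$. By maximality, $D_2\sm N(Z\cup\{x\})$ contains no long claw, and is therefore small. Hence $D_2\cap N(Z)$ is large.

\smallskip
{\it (2) Every $z\in D$ is full or null on $D$.} Otherwise $D_1=D\cap N(z)$ and $D_2=D\sm N[z]$ are large. Consider the induced $t$-vertex paths with first vertex in $D_1$ and all others in $D_2$. By (1) and Lemma~\ref{lem:open}, they satisfy the hypothesis of Lemma~\ref{lem:avoid} for $D_1,D_2$. So for one such path $P$, both regions $D_i\sm N[P]$ are large. Repeat this twice more inside these regions. We obtain a long claw centred at $z$ that is anticomplete to a large part of $D_2$, a contradiction.

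\smallskip
Let $A=D\cap H(D)$. This set is linked. By (2), its vertices are full on $D$ and the other vertices of $D$ are null on $D$. Every large region $E\subseteq D$ has $A\cap E$ large. Indeed, by Lemma~\ref{lem:tight}(b) some linked subset of $E$ contains a full pair, and the first member of that pair lies in $A$.

\smallskip
{\it (3) For every finite $j$, every large region $D'\subseteq D$ contains a region $L$ disjoint from $A$, and a large region each of whose vertices is the centre of a $j$-spider with legs in $L$.} This is trivial for $j=0$. For the step, apply Lemma~\ref{lem:open} in $D'$ with the list $\{D\}$, obtaining $L_1,R,E$. Then $L_1$ is disjoint from $A$. The induction hypothesis in $E$ gives a region $L_2$ and a large region $E'$ of centres.

For $y\in A\cap E'$, let $Q_y\subseteq L_2$ be the union of the legs of its first such spider, and put
\[
X_y=(I\cap R\cap N(y))\sm N[Q_y].
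\]
As $y$ is full on $D$ and the vertices of $Q_y$ are null on $D$, this set is non-empty by (F4). Choose $u\in A\cap E'$ with $|X_u|$ least, and choose $x\in X_u$. The region
\[
Z=\{x\}\cup(R\sm N(u))\cup(R\cap N[Q_u])
\]
is small. It meets every $X_y$, because either $X_y=X_u$ or $X_y\not\subseteq X_u$. Since $A\cap Z$ is $\kappa$-small, intersecting $Z$ with a container gives a region $Z'$ that avoids $A$ and still meets every $X_y$.

A vertex of $X_y\cap Z'$ and its path in $L_1$ give $y$ one more leg. Put $L=L_1\cup L_2\cup Z'$. The vertices of $E'$ that are centres of $(j+1)$-spiders with legs in $L$ form a region, since this property is first-order. This region contains $A\cap E'$, so it is large. This proves (3).

\smallskip
For $j=3$, the region of centres meets $I$ by (F4). So $D\sm A$ contains a long claw $Q$. All its vertices are null on $D$, so $D\sm N[Q]$ is large, a contradiction.
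\end{proof}

Next we pass from vertices to sets of bounded size. Consider internal families of non-empty sets of finitely bounded size, in which no member has an isolated vertex belonging to $I$. Call such a family {\it large} if no $\kappa$-small set disjoint from $I$ meets all its members.

\begin{lemma}\label{lem:generic}
If $\mathcal Q_0,\dots,\mathcal Q_r$ are finitely many large families, then there is $Q\in\mathcal Q_0$ such that, for each $i\ge1$, the members of $\mathcal Q_i$ anticomplete to $Q$ form a large family.
\end{lemma}
\begin{proof}
Write all members as tuples of the same length, allowing repetitions. Let $\rho_{i,a}(X)$ be the least value of $\kappa$ on a set that is disjoint from $I$ and meets every member of $\mathcal Q_i$ whose $a$th entry lies in $X$. This is a cost: for $X=\{x\}$ with $x\in I$, use the set $N(x)$. Also $\rho_{i,a}(X)\le\kappa(X)$ whenever $X$ is disjoint from $I$.

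There is no full pair $(A,B)$ for any two of these costs. If there were, then for all $u,v\in A$ the region $N(u)\cap N(v)$ would be large, and so would meet $I$. Then $A$ would be linked, and hence small by Lemma~\ref{lem:many}.

For each $i\ge1$ and each pair of positions $a,b$ in turn, apply Lemma~\ref{lem:null} to $V(G)$ with the costs $\rho_{0,a}$ and $\rho_{i,b}$ of the current families. Keep only the members whose respective entries lie in the resulting null pair. At the end all the families are large, and any remaining $Q\in\mathcal Q_0$ is as required.
\end{proof}

We can now return to finite graphs. Part (b) below is our substitute for the hitting lemma of Hajebi and Spirkl~\cite{HS} for graphs with no large induced biclique.

\begin{theorem}\label{thm:cont}
For all $k,t,r$ there is $c$ such that the following hold for every finite $kS_{t,t,t}$-free graph $G$ and every independent set $I$ of $G$.
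\begin{enumerate}[(a)]
\item If $X\subseteq V(G)\sm I$ has no scattered subset of size $r$, then $\kappa_I(X)\le c$.
\item Let $\mathcal Q$ be a family of connected sets, each with between $2$ and $r$ vertices, with no $r$ pairwise anticomplete members. Then some $Z\in\mathcal Z_c$ disjoint from $I$ meets every member of $\mathcal Q$.
\end{enumerate}
\end{theorem}
\begin{proof}
Otherwise take an ultraproduct of counterexamples for $c=1,2,\dots$. In case (a) we obtain a large tight set, contrary to Lemma~\ref{lem:many}. In case (b) we obtain a large family, and repeated use of Lemma~\ref{lem:generic} gives $r$ pairwise anticomplete members.
\end{proof}

Taking $X$ to be a clique gives the clique--stable set separation property (see \cite{BLT}), which fails for general graphs~\cite{Goos}.

\begin{corollary}
For each $F\in\mathcal S$, every $F$-free graph has a family of polynomially many vertex sets such that, for every clique and every independent set disjoint from it, some member contains the clique and avoids the independent set.
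\end{corollary}

\section{Independent sets in $kS_{t,t,t}$-free graphs}\label{sec:alg}

Theorem~\ref{thm:cont}(b) will let us destroy all long claws without touching an optimal solution. So until Theorem~\ref{thm:main}, $G$ is a finite graph with no long claw, $k=1$, and $I$ is an independent set of $G$. We describe the decompositions and separators we need (Section~\ref{sec:str}) and then use them in a dynamic programme (Section~\ref{sec:find}).

\subsection{The structure of $S_{t,t,t}$-free graphs}\label{sec:str}

An {\it extended strip decomposition} of a graph $G'$ has a simple host graph, whose vertices we call {\it nodes}. It partitions $V(G')$ into possibly empty {\it classes} $\eta(x)$, $\eta(xy)$ and $\eta(xyz)$, one for each node, edge and triangle of the host. Each edge $e=xy$ has two {\it interfaces} $\eta(e,x),\eta(e,y)\subseteq\eta(e)$. Different interfaces at the same node are completely joined. Every other edge of $G'$ between different classes joins some $\eta(x)$ to an interface at $x$, or some $\eta(xyz)$ to $\eta(xy,x)\cap\eta(xy,y)$. We write $\Pi(x)$ for the union of the interfaces at $x$.

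The {\it particles} are the node classes, the triangle classes, and the following sets for each edge $e=xy$ and each order of its ends:
\[
\eta(e)\sm(\eta(e,x)\cup\eta(e,y)),\qquad
(\eta(x)\cup\eta(e))\sm\eta(e,y),\qquad
\eta(x)\cup\eta(y)\cup\eta(e)\cup\bigcup_z\eta(xyz).
\]

\begin{theorem}[\cite{CS}]\label{thm:three}
If no induced tree of $G'$ contains all of three given vertices, called terminals, then one can find in polynomial time an extended strip decomposition of $G'$ in which each terminal $z$ has its own node $x$ of degree one with $\Pi(x)=\{z\}$.
\end{theorem}

This is usually stated for connected graphs; in general, decompose each component separately. The next result is a reduction to maximum weight matching.

\begin{theorem}[{\cite[Section 3]{CPPT}}]\label{thm:match}
Given vertex weights $w$, an extended strip decomposition, and an independent set $J_P\subseteq P$ for each particle $P$, one can find in polynomial time an independent union $J$ of some of these sets such that $w(J)\ge w(I')$ for every independent set $I'$ that satisfies $w(I'\cap P)\le w(J_P)$ for all $P$.
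\end{theorem}

Take any three pairwise anticomplete induced paths of $G$, each with $t+1$ vertices, and let $X$ be their union. Delete every vertex outside $X$ that is adjacent to one of the first $t$ vertices of one of the paths. In the remaining graph $G'$, an induced tree containing the three first vertices would contain a long claw. So Theorem~\ref{thm:three} applies with these terminals. Fix the resulting decomposition for each such triple of paths, and note that it covers $V(G)\sm N[X]$. These decompositions, and the {\it trivial} one whose only particle is $V(G)$, are the {\it standard} decompositions.

A connected set {\it owns} a node $x$ if it meets two interfaces at $x$ or contains the terminal of $x$. It then meets $\Pi(x)$, and no set anticomplete to it does. The next lemma collects variants of observations from \cite{MMNOPRS,BMNP,CR}.

\begin{lemma}\label{lem:esd}
In a decomposition given by Theorem~\ref{thm:three}, the following hold.
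\begin{enumerate}[(a)]
\item Suppose that at most one interface at each node is declared kept, and the others closed. For every particle $P$ there are at most six nodes such that every connected set that meets $P$ and avoids the closed interfaces at these nodes avoids all closed interfaces.
\item A connected set that meets at most one interface at each node cannot meet three pairwise anticomplete connected sets that each contain a terminal.
\item Let $Q$ be an induced path between two terminals. Let $R$ be a connected set that contains the third terminal and is anticomplete to $Q$. Then every connected set touching both $Q$ and $R$ meets $\Pi(x)$ for some node $x$ owned by $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
A path that passes from one edge class to another, directly or through a node or triangle class, meets the interfaces of both edges at a common end. We use this throughout.

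(a) Take the at most three nodes that define $P$ (for an edge particle, the ends of the edge), and the other ends of the edges kept at these nodes. Follow a path of the set starting in $P$. The first edge class it meets is that of $P$, or is entered through an interface at a node defining $P$, which must be kept. So both ends of that edge were chosen. Hence the path meets no closed interface of that edge, and cannot pass to another edge class.

(b) Each of the three sets owns an end of every edge whose class it meets. If two of them met $\Pi(x)$, they would meet the same interface $\eta(e,x)$ and neither would own $x$. Both would then own the other end of $e$, which is impossible. So each $\Pi(x)$ meets at most one of the three sets.

The given set meets at most one edge class, so it lies in a class $\eta(x)$ or in the largest particle of an edge $xy$. Any of the three sets that meets it therefore meets $\Pi(x)$ or $\Pi(y)$. So at most two do.

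(c) The path $Q$ has no triangle, so it meets at most two interfaces at each node. Consider the edges whose classes it meets, and join two of them when $Q$ meets their interfaces at a common end. This structure is connected, and each end of an edge is joined to at most one other edge. So it is a chain whose two free ends are the nodes of the two terminals. In particular, $Q$ owns both ends of every edge of the chain.

Let $\Pi$ be the union of $\Pi(x)$ over the owned nodes. Let $\Omega$ be the union of the classes of these nodes, of the edges of the chain, and of the triangles containing such an edge. Then $Q\subseteq\Omega$ and $N(\Omega)\subseteq\Pi$. The set $R$ avoids $\Pi$ and its terminal is not in $\Omega$, so $R$ avoids $\Omega\cup\Pi$. A connected set that touches $Q$ and avoids $\Pi$ lies in $\Omega$, and so does not touch $R$.
\end{proof}

Call a connected set $C$ {\it closed} if $N(C)\cap I=\emptyset$, and write $\kappa_C$ for $\kappa_{I\cap C}$. An {\it enclosure} of a closed set $C$ is a sequence of pairwise anticomplete connected sets $B_1,\dots,B_q$, called {\it blocks}, such that each block is anticomplete to $C$ and every vertex of $N(C)$ has a neighbour in some block. Let $W_j$ be the set of vertices of $N(C)$ whose first adjacent block is $B_j$. For a set $J$ of indices, put
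\[
G_J=C\cup\bigcup_{j\in J}(W_j\cup B_j),\qquad G_j=G_{\{j\}}.
\]
Note that $B_i$ is anticomplete to $G_j$ when $i<j$. Fix $m=tf^3$ and $s=m^2$. The next lemma plays the role of the separator lemmas in \cite{HS,CR}.

\begin{lemma}\label{lem:sep}
There is a constant $c$, depending only on $t$, with the following property. If $C$ has an enclosure with $s$ blocks and contains scattered vertices $h_1,\dots,h_m$, then for some $j$ two of these vertices lie in different components of $G_j-S$, where $S\subseteq N[C]\sm I$ and $\kappa_C(S)\le c$.
\end{lemma}
\begin{proof}
Take an ultraproduct of counterexamples, with $I\cap C$ as the independent set. Let $Z$ consist of $h_1,\dots,h_m$ and all vertices adjacent to two of them. This is a region in $N[C]\sm I$. Let $\mathcal L(a,j)$ be the family of $t$-vertex paths $Q$ in $G_j-Z$ for which $h_aQ$ is an induced path. Let $\mathcal P(a,b,j)$ be the family of paths $Q$ in $G_j-Z$ with at most $t$ vertices for which $h_aQh_b$ is an induced path. All these paths $Q$ have at least two vertices, so their {\it traces} $Q\cap N[C]$ have no isolated vertex in $I\cap C$. Call a family of such paths large if its family of traces is large.

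From large families with different indices $j$, we can choose pairwise anticomplete members. Treat the families in decreasing order of $j$. Choose $Q$ by applying Lemma~\ref{lem:generic} to the traces, and restrict the remaining families accordingly. Then discard the members whose traces meet $N(Q\cap B_j)$. This region is disjoint from $C$, so the families stay large. Finally, the blocks of the remaining families are anticomplete to $G_j$.

Since there is no long claw, for each $a$ at most two families $\mathcal L(a,j)$ are large. Discard these at most $2m$ indices, and assign different remaining indices $j_{ab}$ to the pairs $\{a,b\}$.

Suppose every $\mathcal P(a,b,j_{ab})$ is large. Each has a large subfamily whose members are all adjacent to the same set of at most $t$ other vertices $h_i$. As $m=tf^3$, with positive probability a random $f$-subset of the $h_i$ contains no pair together with one of its other vertices. Anticomplete members for the pairs in this subset give an induced proper subdivision of $K_f$, a contradiction.

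So for some $a,b,j$, a small set $S'\subseteq N[C]\sm(I\cup Z)$ meets all members of $\mathcal L(a,j)$ and $\mathcal P(a,b,j)$. Then $S=S'\cup(Z\sm\{h_a,h_b\})$ is small and meets every induced path from $h_a$ to $h_b$ in $G_j$. This contradicts the choice of the ultraproduct.
\end{proof}

From now on, fix $c$ large enough for Lemma~\ref{lem:sep}, for Theorem~\ref{thm:cont} with $k=1$ and $r=m$, and to bound the complexity of every set $N(v)$. Put $c^*=(6t+12)c$ and $p=2^sc^*$. A {\it state} is a closed set $C$ that has an enclosure with at most $s$ blocks satisfying
\[
\kappa_C(W_j)\le2^{s-j}c^*\quad\text{for every }j.
\]
In particular, $\kappa_C(N(C))\le p$. Each position has a budget equal to $c^*$ plus the budgets of all later positions. So when a block is dropped, the later blocks can be merged freely. This is what keeps definitions short.

A {\it territory} of $v\in C$ is the component $T_v$ containing $v$ of some $C-S_v$, where $S_v\subseteq C\sm I$, $v\notin S_v$ and $\kappa_C(S_v)\le c$.

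\begin{lemma}\label{lem:gain}
Let $C$ be a state with $s$ blocks. Let $X\subseteq C$ have at most $3t+3$ vertices, each with a territory, and let $T$ be the union of these territories. Let $J$ be a set of more than $2|X|$ indices, and put
\[
\Gamma=G_J-N[X]-(C\cap N[T]).
\]
Let $S\subseteq N[C]\sm I$ with $\kappa_C(S)\le6c$. If connected sets $A_1,A_2\subseteq C$ lie in different components of $\Gamma-S$, then one of them lies in a state properly contained in $C$.
\end{lemma}
\begin{proof}
Shrink $S$ to a minimal set separating $A_1$ from $A_2$ in $\Gamma$, and let $M_1,M_2$ be their components in $\Gamma-S$. Every vertex of $S$ has a neighbour in both. Each set $B_j\cup(W_j\cap(\Gamma-S))$ with $j\in J$ lies in a single component. By symmetry, assume that the set $J'$ of indices $j\in J$ with $B_j\not\subseteq M_1$ has more than $|X|$ elements. Call the blocks with indices outside $J'$ {\it retained}.

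Let $C'$ be the component of $M_1\cap C$ containing $A_1$. It avoids $A_2$. We have
\[
N(C')\subseteq S^*\cup\bigcup_{j\notin J'}W_j,\qquad\text{where }\ S^*=N(C')\cap\Bigl(S\cup\bigcup_{v\in X}(S_v\cup N(v))\Bigr).
\]
The neighbours of $C'$ in $C$ lie in $S$ or in some $S_v$, so $C'$ is closed. As $C'$ avoids each $N(v)$ with $v\in X$, we have $\kappa_{C'}(S^*)\le6c+2c|X|\le c^*$.

As new blocks take the components of the union of $M_2$, $T$ and the retained blocks. They form an enclosure of $C'$, and there are at most $1+|X|+s-|J'|\le s$ of them. Order them by the first retained block they contain, and put those containing none last.

It remains to check the budgets. Let $j_0=\min J'$. For $i<j_0$, the block $B_i$ is anticomplete to $M_2\cup T$. So it is still the $i$th block, and its part of $N(C')$ lies in $W_i$. A new block whose first retained block is $B_i$ with $i>j_0$ has position at most $i-1$. Its part of $N(C')$ lies in $S^*\cup W_i\cup\dots\cup W_s$, and so has cost at most
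\[
c^*+\sum_{j=i}^s2^{s-j}c^*=2^{s-(i-1)}c^*.
\]
The part of any other new block lies in $S^*$. Hence $C'$ is a state.
\end{proof}

\subsection{Finding a maximum weight independent set}\label{sec:find}

Replace the weight $w(v_i)$ of the $i$th vertex by $2^nw(v_i)+2^{i-1}$, where $n=|V(G)|$. The optimal solution is now unique, and we let $I$ denote it. For every closed set $D$, the set $I\cap D$ is non-empty and is the unique optimal solution in $D$.

The algorithm keeps a {\it table} of all components of the graphs $G-Z$ with $Z\in\mathcal Z_{2p}$. For each entry $D$ it stores an independent set $J_D\subseteq D$, initially a single vertex. In one {\it round}, it does the following for every entry $D$ and every standard decomposition covering $D$.
\begin{enumerate}
\item For each particle $P$ and each $Z\in\mathcal Z_{2p}$, choose for every component $E$ of $D-Z$ a heaviest set of the form $J_{D'}\cap E\cap P$, and form the union of these sets. Let $J_P$ be the heaviest union obtained for $P$.
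\item Combine the sets $J_P$ by Theorem~\ref{thm:match}, and replace $J_D$ by the result if it is heavier.
\end{enumerate}
After as many rounds as there are entries, it returns the union of the sets $J_D$ over the components $D$ of $G$. This takes polynomial time.

For the analysis, a {\it piece} is a closed entry. Its {\it order} is the least $r$ for which it is a component of $G-Z$ with $Z\in\mathcal Z_r$. The {\it solved} pieces form the smallest family that contains all one-vertex pieces and obeys the following rule.
\begin{quote}
A piece $D$ is solved if, for some standard decomposition covering $D$, every particle $P$ has a set $Z\in\mathcal Z_{2p}$ disjoint from $I\cap D$ such that each component of $D-Z$ meeting $P$ lies in a solved piece.
\end{quote}
Once the solved pieces used in the rule store their parts of $I$, the next round has $w(J_P)\ge w(I\cap D\cap P)$ for all $P$, and so sets $J_D=I\cap D$. Hence at the end $J_D=I\cap D$ for every solved piece $D$. Each component of $G$ is a piece, and is a state with no blocks. So the next lemma shows that the algorithm returns $I$.

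\begin{lemma}\label{lem:solved}
Every piece contained in a state is solved.
\end{lemma}
\begin{proof}
Let $C$ be a minimal state containing an unsolved piece. Take $Z\in\mathcal Z_p$ that contains $N(C)$ and avoids $I\cap C$. The components of $C-Z$ are pieces of order at most $p$. By the rule with the trivial decomposition, one of them is unsolved.

The rule also lets us {\it refine} an unsolved piece $D\subseteq C$. Suppose a standard decomposition covers $D$, and each particle $P$ is given a set $S_P$ disjoint from $I$ with $\kappa_C(S_P)\le r$. Then for some $P$, there is an unsolved piece in $D\sm S_P$ that meets $P$, and its order exceeds that of $D$ by at most $r$. With the trivial decomposition, this lets us avoid a single set. Refinement requires the orders to stay at most $2p$. This holds below, since every chain of refinements adds less than $100tc\le p$.

\smallskip
{\it (1) The enclosure of $C$ has exactly $s$ blocks.} Otherwise take $x\in I\cap C$ and refine to avoid $N(x)$. The resulting unsolved piece is not $\{x\}$, so it lies in a component of $C-N[x]$. With $\{x\}$ as a new last block, that component is a smaller state, a contradiction.

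\smallskip
Call $v\in C$ {\it light} if it has a territory containing no unsolved piece. Fix such a territory $T_v$ and its set $S_v$. An unsolved piece in $C$ that avoids $S_v$ also avoids $N[T_v]$. So we can avoid $N[T_v]$ by increasing the order by at most $c$.

\smallskip
{\it (2) Some unsolved piece $D_0\subseteq C$ of order at most $p+c$ has only light vertices.} Every $x\in I\cap C$ is light, with $T_x=\{x\}$. Among any $m$ scattered vertices of $C$, Lemma~\ref{lem:sep} separates two in some $G_j$ by a set $S$. Apply Lemma~\ref{lem:gain}, with $X=\emptyset$ and $J=\{j\}$, to their components in $C-S$. One of these lies in a smaller state, so one of the two vertices is light. By Theorem~\ref{thm:cont}(a), the vertices of $C$ that are not light form a set with $\kappa_C\le c$. Refine to avoid it.

\smallskip
We will use the path construction of Gy\'arf\'as~\cite{Gya}. Start with a connected set $K_0$ and $q_1\in K_0$. Given a component $K_i$ of $K_{i-1}-N[q_i]$, choose $q_{i+1}\in K_{i-1}\cap N(q_i)$ with a neighbour in $K_i$. The path $q_1q_2\dots$ is induced. The way we cut this path in the next step follows \cite{BMNP}.

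\smallskip
{\it (3) Put $d=(3t+16)c$. Every unsolved piece $D\subseteq D_0$ of order $r\le p+c+d$ contains two anticomplete unsolved pieces of order at most $r+d$.} Suppose instead that all members of the family $\mathcal A$ of such pieces in $D$ touch each other. Run the construction from $K_0=D$. As long as some members of $\mathcal A$ avoid $N[\{q_1,\dots,q_i\}]$, they lie in one component, which we take as $K_i$. So the closed neighbourhood of some induced path $Q=q_1\dots q_\ell$ in $D$ meets every member of $\mathcal A$. Take $\ell$ least. Then $\ell\ge3t+5$, since otherwise we could refine $D$ to avoid $N[Q]$. Some $A_0\in\mathcal A$ is anticomplete to $Q-q_\ell$, and so contains a neighbour of $q_\ell$.

Put $Q'=q_1\dots q_{\ell-t-2}$ and $R=\{q_{\ell-t},\dots,q_\ell\}\cup A_0$. These sets are connected and anticomplete. Take the standard decomposition for the two end segments of $Q'$ and the path $q_{\ell-t}\dots q_\ell$, with terminals $q_1$, $q_{\ell-t-2}$ and $q_{\ell-t}$. It covers $Q'$ and $R$. Let $X$ consist of these three paths and $q_{\ell-t-1}$, and refine $D$ to avoid $N[X]$.

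If $D$ meets two interfaces at a node $x$, close all interfaces at $x$ and choose vertices $u_x,v_x\in D$ in two of them. Then $\Pi(x)\subseteq N[\{u_x,v_x\}]$. At any other node, keep the interface that meets $D$, if there is one. Let $S_P$ be the union of the sets $S_{u_x}$ and $S_{v_x}$ over the nodes given for $P$ by Lemma~\ref{lem:esd}(a).

Refining once more gives $A\in\mathcal A$ that avoids $N[X]$ and all closed interfaces. Hence $A$ avoids $\Pi(x)$ for every node $x$ owned by $Q'$. But $A$ meets $N[Q]$, so it touches $Q'$. It also touches $A_0$, so it touches $R$. This contradicts Lemma~\ref{lem:esd}(c) and proves (3).

\smallskip
Applying (3) twice gives three pairwise anticomplete unsolved pieces in $D_0$. In each, run the path construction for $t$ steps, refining so that every $K_i$ contains an unsolved piece. We obtain three paths with $t+1$ vertices. Let $X$ be their union, let $T=\bigcup_{v\in X}T_v$, and take their standard decomposition. Adding to each path its set $K_t$ gives pairwise anticomplete connected sets $R_1,R_2,R_3$. Each is covered by the decomposition and contains a terminal and an unsolved piece.

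For each node $x$ we choose a set $S_x\subseteq N[C]\sm I$ with $\kappa_C(S_x)\le c$, and keep at most one interface.
\begin{itemize}
\item If $\Pi(x)$ meets a block, choose a vertex $b\in\Pi(x)$ in some block $B_j$. Keep the interface containing $b$, put $S_x=N(b)\cap N(C)$, and say that $x$ {\it spoils} $j$.
\item Otherwise, consider the edges within $N[C]$ that join different interfaces at $x$. No two of them are anticomplete, so Theorem~\ref{thm:cont}(b) gives a set $S_x$ meeting them all. At most one interface at $x$ meets $N[C]\sm S_x$, and we keep it.
\end{itemize}
In both cases, a vertex of a closed interface at $x$ that lies in $N[C]$ or in a block belongs to $S_x$ or to the block spoiled by $x$.

Let $S_P$ be the union of the sets $S_x$ over the nodes given for $P$ by Lemma~\ref{lem:esd}(a). Refine an unsolved piece first to avoid $N[T]$, and then with these sets. We obtain a particle $P$ and an unsolved piece $A_1$ that meets $P$ and avoids $S_P\cup N[T]$. Let $J$ be the set of indices spoiled by none of the nodes chosen for $P$. Then $|J|\ge s-6>2|X|$.

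Define $\Gamma$ as in Lemma~\ref{lem:gain}, and let $M$ be the component of $\Gamma-S_P$ containing $A_1$. By Lemma~\ref{lem:esd}(a), $M$ avoids all closed interfaces. By Lemma~\ref{lem:esd}(b), it is disjoint from some $R_i$. Refine the unsolved piece in $R_i$ to a piece $A_2$ that avoids $S_P\cup N[T]$. Then $A_1$ and $A_2$ are unsolved and lie in different components of $\Gamma-S_P$. By Lemma~\ref{lem:gain}, one of them lies in a smaller state. This contradicts the choice of $C$.
\end{proof}

\begin{theorem}\label{thm:main}
For every graph $F$ each of whose components is a path or a subdivided claw, the {\sc maximum weight independent set} problem can be solved in polynomial time for $F$-free graphs.
\end{theorem}
\begin{proof}
We may assume that $F=kS_{t,t,t}$. Let $G$ be $F$-free and let $I$ be an optimal solution. No $k$ long claws of $G$ are pairwise anticomplete. By Theorem~\ref{thm:cont}(b), there is a constant $c'$ depending only on $F$ such that some $Z\in\mathcal Z_{c'}$ avoids $I$ and meets every long claw.

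For every $Z\in\mathcal Z_{c'}$ such that $G-Z$ has no long claw, run the algorithm above on $G-Z$. By Lemma~\ref{lem:solved}, it finds an optimal solution of $G-Z$. The heaviest of these solutions under the original weights has weight $w(I)$.
\end{proof}

Together with Alekseev's theorem~\cite{Ale82}, this gives the dichotomy.

\begin{corollary}
Let $M$ be a finite set of graphs. If $M$ contains a member of $\mathcal S$, then MWIS can be solved in polynomial time for $M$-free graphs. Otherwise, even MIS is NP-hard for $M$-free graphs.
\end{corollary}

\section{Conclusion}\label{sec:con}

We have shown that excluding a forest from $\mathcal S$ yields polynomial families of containers, and we have used them to classify the complexity of MIS and MWIS in all finitely defined classes. The constants in Theorem~\ref{thm:cont} and Lemma~\ref{lem:sep} come from compactness, so the proof gives no explicit value for the exponent of the running time. It is an open problem whether the exponent can be made polynomial in $|V(F)|$.

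A second question concerns the scope of Theorem~\ref{thm:cont}. Lemmas~\ref{lem:null} and~\ref{lem:avoid} hold whenever some bipartite graph is excluded, whereas the later steps use the shape of $F$. Does the theorem remain true when $kS_{t,t,t}$ is replaced by an arbitrary forest, or by an arbitrary bipartite graph?

\end{document}
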